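\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\renewcommand{\theintrothm}{\Alph{introthm}}

\newcommand{\G}{\Gamma}
\newcommand{\HH}{\mathbb H}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\GG}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\ct}{\hat i}
\newcommand{\til}{\widetilde}

\begin{document}

\title[Cannon-Thurston maps and algebraic limits]{Cannon-Thurston maps and algebraic limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G$ be a convex cocompact Kleinian group which is not a free product. We show that along any algebraically convergent sequence of discrete faithful representations of $\G$, the Cannon-Thurston maps converge outside a countable set, and we determine exactly where the convergence fails to be uniform. For closed surface groups we bound the $p$-variation of these maps uniformly, for every $p>2$. It follows that the limit set of any non-elementary geometric limit of such groups is locally connected.

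\medskip
\noindent{\bf MSC classification: 30F40; 57M50}
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\G$ be a non-elementary convex cocompact Kleinian group which is not a free product. Each discrete faithful representation $\rho$ of $\G$ in $PSL_2(\mathbb C)$ has a Cannon-Thurston map, or $CT$-map: a continuous equivariant map $\ct_\rho$ from the limit set $\Lambda_\G$ onto the limit set of $\rho(\G)$ \cite{Floyd,CT,Mj14,DM}. Thurston's Problem 14 in \cite{Thurston} concerns the dependence of this map on $\rho$. We consider two forms of the problem.
\begin{enumerate}
\item At which points, and how uniformly, do $CT$-maps converge when the representations converge only algebraically?
\item Does some bound on the oscillation of $CT$-maps hold throughout the deformation space?
\end{enumerate}

Mj and Series \cite[Theorem A]{MS2} proved that the $CT$-maps converge uniformly when convex cocompact representations converge strongly to a totally degenerate group without parabolics. Miyachi \cite{Miyachi} had treated surface groups of bounded geometry, and the statement for strong limits of arbitrary finitely generated groups is given in \cite[\S5]{MjICM}. Without strong convergence less is known. For geometrically finite sequences, pointwise convergence holds if the algebraic and geometric limits are both geometrically finite \cite{MS1}. It fails at countably many points in Brock's examples \cite{Brock}, by \cite[Theorem C]{MS2}. For sequences of quasi-Fuchsian groups, Mj and Ohshika \cite{MO} determined exactly when and where it fails.

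Our first result applies to every algebraically convergent sequence $\rho_n\to\rho_\infty$. Write $\ct_n$ for the $CT$-map of $\rho_n$ and fix $O\in\HH^3$. We say that $\ct_n\to\ct_\infty$ \emph{uniformly at} $\xi\in\Lambda_\G$ if $\ct_n(\xi_n)\to\ct_\infty(\xi)$ whenever $\xi_n\to\xi$. This implies convergence at $\xi$, and it holds at every $\xi$ if and only if the convergence is uniform. Call $\xi$ \emph{exceptional} if, along some subsequence, there are $g_n\in\G$ such that $g_nO\to\xi$ while $\rho_n(g_n)O$ stays bounded in $\HH^3$.

\begin{introthm}\label{thmA}
Let $\G$ be a non-elementary convex cocompact Kleinian group which is not a free product. Let $\rho_n$ be any discrete faithful representations of $\G$ converging algebraically to $\rho_\infty$, and let $E\subset\Lambda_\G$ be the set of exceptional points.
\begin{enumerate}
\item For each $\delta>0$ there are $N$ and $r_n\to0$ such that the set on which $|\ct_n-\ct_\infty|>\delta$ is covered by $N$ balls of radius $r_n$.
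\item $\ct_n\to\ct_\infty$ uniformly at $\xi$ if and only if $\xi\notin E$.
\item Every point of $\ct_\infty(E)$ is a parabolic fixed point of $\rho_\infty(\G)$. In particular $E$ is countable.
\item If $\rho_\infty(\G)$ is geometrically finite, then $\ct_n(\xi)\to\ct_\infty(\xi)$ for every $\xi$.
\end{enumerate}
\end{introthm}

The set $E$ is empty exactly when the convergence is strong, so (2) contains \cite[Theorem A]{MS2}. The groups $\rho_n(\G)$ may have parabolics and degenerate ends, and nothing is assumed about geometric limits. The question whether pointwise convergence can fail when the algebraic limit is geometrically finite was left open in \cite{MS2}. Part (4) answers it for the present class of groups; for quasi-Fuchsian sequences the answer is contained in \cite{MO}. Brock's examples show that the hypothesis in (4) cannot be dropped.

Theorem~\ref{thmA} does not say at which exceptional points pointwise convergence fails, as \cite{MO} does in the quasi-Fuchsian case. Nor do we treat free products, or base groups $\G$ with parabolics.

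Since $E$ can be non-empty, $CT$-maps have no common modulus of continuity, even over compact sets of representations. Our second result shows that for surface groups this is only a matter of parametrisation.

\begin{introthm}\label{thmB}
Let $\G$ be a Fuchsian group with $S=\HH^2/\G$ a closed orientable surface, and let $\epsilon>0$, $p>2$. There is $C=C(S,\epsilon,p)$ with the following property. If $\rho$ is discrete and faithful, and $d(O,\rho(g)O)\ge\epsilon$ for all $g\neq1$, then
\[
\sum_{j=1}^{N}|\ct_\rho(\xi_j)-\ct_\rho(\xi_{j-1})|^p\le C
\]
for all cyclically ordered points $\xi_0,\xi_1,\dots,\xi_N=\xi_0$ of $\Lambda_\G=S^1$. Moreover there is a homeomorphism $\theta$ of $S^1$ such that $\ct_\rho\circ\theta$ is $\alpha$-H\"older for every $\alpha<1/2$, with constant depending only on $S,\epsilon$ and $\alpha$.
\end{introthm}

A curve which fills the sphere has infinite $p$-variation for $p<2$, so the thresholds $2$ and $1/2$ are optimal.

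\begin{introcor}\label{corC}
With $\G$ as in Theorem~\ref{thmB}, let $\rho_n$ be discrete faithful representations whose images converge geometrically to a non-elementary Kleinian group $H$. Then there are homeomorphisms $\theta_n$ of $S^1$ such that a subsequence of $\ct_n\circ\theta_n$ converges uniformly to a map onto $\Lambda_H$. In particular $\Lambda_H$ is locally connected.
\end{introcor}

Here the $\rho_n$ need not converge and $H$ may be infinitely generated. Local connectivity of connected limit sets of finitely generated groups is due to Mj \cite{Mj14}.

All three results come from one estimate, Theorem~\ref{key}: if an arc of $S^1$ has large image as seen from a thick point $x\in\HH^3$, then it contains the fixed points of an element which moves $x$ a bounded distance. The proof uses a version of the ladder introduced in \cite{Mitra} and developed in \cite{Mj14}. In place of split geometry we use a degree argument to find paths in the ladder, and the volume growth theorem of Brock, Canary and Minsky \cite{BCM} to bound their visual size. Summing visual sizes along a path goes back to Floyd \cite{Floyd}.

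Section~\ref{sec:background} collects the results we quote and adapts the volume growth theorem to our needs. Section~\ref{sec:sheets} contains the degree argument. In Section~\ref{sec:surface} we prove the main estimate, Theorem~\ref{thmB} and Corollary~\ref{corC}. In Section~\ref{sec:limits} we pass to general $\G$ and prove Theorem~\ref{thmA}.

\section{Background}\label{sec:background}

\subsection{Kleinian groups}

Kleinian groups are assumed torsion free; see \cite{Marden} for general background. Throughout, $\G$ is as in Theorem~\ref{thmA} and $\DD(\G)$ is its space of discrete faithful representations. If $\HH^3/\G$ is closed then Theorem~\ref{thmA} is immediate from Mostow rigidity, so we exclude this case. Each $g\ne1$ in $\G$ has attracting and repelling fixed points $g^\pm\in\Lambda_\G$. It is \emph{primitive} if it generates a maximal cyclic subgroup.

Given $\rho\in\DD(\G)$, let $M=\HH^3/\rho(\G)$, let $\CC\subset\HH^3$ be the convex hull of the limit set, and let $C_M=\CC/\rho(\G)$. The letter $C$ denotes constants which may change from line to line. They depend on $\G$ and on the parameters in the statement being proved, but never on $\rho$.

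A point is \emph{$\epsilon$-thick} for a group if every non-trivial element moves it by at least $\epsilon$. We use the following standard consequences of packing and the Margulis lemma.
\begin{itemize}
\item[(M1)] If $x$ is $\epsilon$-thick, then at most $C(\epsilon,L)$ elements move $x$ by at most $L$, and all points within distance $L$ of $x$ are $\epsilon'(\epsilon,L)$-thick.
\item[(M2)] A point moved at most $L$ by two non-commuting elements is $\epsilon(L)$-thick. Hence for \emph{every} $x\in\HH^3$, the $g\in\G$ with $d(x,\rho(g)x)\le L$ lie in at most $C(L)$ maximal cyclic subgroups.
\item[(M3)] If $\epsilon$ is less than the Margulis constant, the points of $\HH^3$ which are not $\epsilon$-thick form a union of horoballs and tubes, whose mutual distances are bounded below in terms of $\epsilon$. We call these the \emph{thin components}.
\end{itemize}

\subsection{Visual size}

We use the ball model with centre $O$. We write $|z-w|$ for Euclidean distance and $[z,w]$ for the geodesic with finite or ideal endpoints $z,w$. The \emph{visual diameter} of a set from $x$ is the angular diameter of its radial projection to the unit tangent sphere at $x$. A convex set at distance $R$ from $x$ has visual diameter at most $Ce^{-R}$. If a connected set is covered by finitely many sets, its visual diameter is at most the sum of theirs.

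\begin{lemma}\label{tube}
Let $g\in PSL_2(\mathbb C)$ satisfy $d(x,gx)\ge\epsilon$. Then
\[
\{y: d(y,gy)\le L,\ d(x,y)\ge R\}
\]
is covered by two sets of visual diameter at most $C(\epsilon,L)e^{-R/2}$ from $x$.
\end{lemma}

\begin{proof}
Lift $g$ to $SL_2(\mathbb C)$ and assume that $x$ has stabiliser $SU(2)$. The quadratic form $w\mapsto\det(w,gw)$ on $\mathbb C^2$ factors as $\kappa\det(w,w_1)\det(w,w_2)$ with $w_1,w_2$ unit vectors. If its coefficients are small then $g$ is close to $\pm I$, so $|\kappa|$ is bounded below in terms of $\epsilon$.

Write $y=kax$ with $k\in SU(2)$ and $a=\operatorname{diag}(e^{r/2},e^{-r/2})$, where $r=d(x,y)$. The ray from $x$ through $y$ ends at the point represented by $w=ke_1$. If $d(y,gy)\le L$, the entries of $a^{-1}k^{-1}gka$ are bounded, and the lower left entry is $e^r\det(w,gw)$. So $|\det(w,w_i)|\le Ce^{-r/2}$ for $i=1$ or $2$. Finally, $2|\det(w,w_i)|$ is the chordal distance between the points represented by $w$ and $w_i$.
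\end{proof}

Let $S$ be a closed orientable surface of genus at least $2$. We identify the circles at infinity of $\til S$ for all hyperbolic metrics $m$ on $S$ with one circle $S^1$. By the area bound there is $L_0=L_0(S)\ge1$ such that, for every $m$, each point of $\til S$ is moved at most $L_0$ by some primitive element.

\begin{lemma}\label{loops}
Given $\epsilon,\delta>0$ there is $L=L(S,\epsilon,\delta)$ such that the following holds for every $m$. If $q\in\til S$ is $\epsilon$-thick and $A,A'\subset S^1$ are arcs of visual length at least $\delta$ from $q$, then some primitive $g$ with $d_m(q,gq)\le L$ has $g^+\in A$ and $g^-\in A'$.
\end{lemma}

\begin{proof}
Otherwise take counterexamples with $L\to\infty$, place $q$ at the centre of the disc, and pass to a limit of the groups and the arcs. The limit group is discrete and has coarea at most $2\pi|\chi(S)|$. Its pairs of hyperbolic fixed points are therefore dense in $S^1\times S^1$. Choose an element whose fixed points are interior to the limit arcs. Its approximants, or their primitive roots, give a contradiction.
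\end{proof}

\subsection{Algebraic and geometric convergence}\label{sec:conv}

Algebraic convergence is convergence on each element of $\G$. Geometric convergence is convergence of the images as closed subsets of $PSL_2(\mathbb C)$. The convergence $\rho_n\to\rho_\infty$ is \emph{strong} if it is algebraic and $\rho_n(\G)\to\rho_\infty(\G)$ geometrically.

Fix a finite generating set of $\G$, and let $\DD_B$ be the set of $\rho\in\DD(\G)$ under which each generator moves $O$ by less than $B$. This set is open, with compact closure in $\DD(\G)$. By (M2), $O$ is uniformly thick for $\rho\in\DD_B$. Hence if $\rho_n\to\rho_\infty$ algebraically, then
\begin{equation}\label{const}
\rho_n(g_n)\to\rho_\infty(g)\quad\Longrightarrow\quad g_n=g\ \text{ for large }n.
\end{equation}
The convergence is strong if and only if for each $L$, only finitely many $g$ satisfy $d(O,\rho_n(g)O)\le L$ for some $n$ \cite[Proposition 5.3]{MS1}. This says that there are no exceptional points.

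We need three known results on deformation spaces.

\begin{theorem}\label{known}\
\begin{enumerate}
\item[(a)] Every $\rho\in\DD(\G)$ is a strong limit of convex cocompact representations whose hulls $\CC$ have non-empty interior.
\item[(b)] The hulls of such representations fall into finitely many classes up to $\G$-equivariant homeomorphism.
\item[(c)] Suppose that $\rho_n\to\rho_\infty$ algebraically and $\rho_n(\G)\to H$ geometrically. Remove from $M_\infty=\HH^3/\rho_\infty(\G)$ the $\epsilon$-thin neighbourhoods of its cusps, for any small $\epsilon$. Then each geometrically infinite end of the remaining manifold has a neighbourhood on which the covering $M_\infty\to\HH^3/H$ is injective.
\end{enumerate}
\end{theorem}

Part (a) is the strong form of the density theorem. See \cite{BCM,BS,NS} for strong approximation by geometrically finite groups, and \cite{AL} for the description of the strong topology by end invariants, which includes the opening of rank one cusps. If a hull is planar, a small quasiconformal deformation gives it interior. Part (b) is the finiteness of the set of marked homeomorphism types, valid when the boundary is incompressible and contains no tori \cite{CM,ACM}. Part (c) is \cite[Proposition 5.2]{AC}. It rests on the covering theorem of Thurston and Canary \cite{Canary}, and applies because $M_\infty$ is tame \cite{Bonahon}.

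\subsection{Cannon-Thurston maps}

The next statement is due to Floyd in the geometrically finite case. In general, countability follows from the description of the fibres as the equivalence classes generated by the leaves of countably many lifted ending laminations.

\begin{theorem}[\cite{Floyd,Mj14,Mj14b,DM}]\label{ct}
Every $\rho\in\DD(\G)$ has a $CT$-map $\ct_\rho$, and its fibres are countable. If $\rho(\G)$ is geometrically finite, the fibre over the fixed point of a parabolic $\rho(g)$ is $\{g^+,g^-\}$.
\end{theorem}

The map $\ct_\rho$ sends $g^+$ to the attracting, or parabolic, fixed point of $\rho(g)$. Thus $\ct_\rho(g^+)$ is continuous in $\rho$ for the algebraic topology. We refer to the points $g^+$ simply as \emph{fixed points}. They are dense in $\Lambda_\G$.

\subsection{Volume growth}

Here $\G=\pi_1(S)$ and $\nu=|\chi(S)|$.

\begin{theorem}[{\cite[Volume Growth Theorem]{BCM}}]\label{bcm}
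There are constants $c_1$ and $\mu$ depending only on $S$, with $\mu$ less than the Margulis constant, such that the following holds for all $\rho\in\DD(\G)$ and $r\ge1$. If $o\in C_M$ is $\mu$-thick, the set of points of $C_M$ which can be joined to $o$ by a path of length at most $r$ in the $\mu$-thick part has volume at most $c_1r^\nu$.
\end{theorem}

Short cuts through tubes can make the growth exponential in the metric of $M$. What matters for us is that the exponent is less than $1$.

\begin{prop}\label{growth}
Let $\rho$ be quasi-Fuchsian and let $o\in C_M$ be $\mu$-thick. The $\mu$-thick points of $C_M$ within distance $R\ge1$ of $o$ in $M$ are covered by $Ce^{3R/4}$ unit balls.
\end{prop}

\begin{proof}
In this proof thick means $\mu$-thick. Consider two points on the boundary of a tube of radius $t$ in $\HH^3$, whose coordinates differ by $l$ along the axis and by $\varphi\in[0,\pi]$ around it. Their distance $r$ satisfies
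\[
\sinh^2(r/2)=\cosh^2t\,\sinh^2(l/2)+\sinh^2t\,\sin^2(\varphi/2).
\]
Their distance along the boundary is therefore
\begin{equation}\label{detour}
(l^2\cosh^2t+\varphi^2\sinh^2t)^{1/2}\le\pi\sinh(r/2)\le2re^{r/2}.
\end{equation}
In particular two thick points in a unit ball are joined by a thick path of bounded length. A \emph{crossing} is a geodesic segment in a thin tube with both ends on its boundary. Let $B\subset M$ be a unit ball and $r\ge1$.

(i) \emph{The points of $C_M$ joined to $B\cap C_M$ by thick paths of length at most $r$ are covered by $Cr^\nu$ unit balls.} Take a maximal $1$-separated set of such points. Only boundedly many lie within distance $1$ of $\partial C_M$, by (M1) and because $\partial C_M$ consists of two incompressible hyperbolic surfaces of bounded area. By (M3) and the convexity of tubes, each of the others is the centre of an embedded thick half-ball of definite radius in $C_M$. Now apply Theorem~\ref{bcm}.

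(ii) \emph{The endpoints of crossings of length at most $r$ starting in $B$ are covered by $Ce^{r/2}$ unit balls.} Indeed $B$ meets boundedly many tubes. The boundary of each is a flat torus with an essential loop of bounded length, so an intrinsic ball of radius $s\ge1$ in it is covered by $Cs$ unit balls. Now use the first inequality in \eqref{detour}.

Join $o$ to a thick point $y\in C_M$ by a geodesic of length at most $R$. It lies in $C_M$. Let $r_1\ge r_2\ge\cdots$ be the lengths of its crossings, followed by zeros. Fix $k_0$ with $\sum_{j\le k_0}1/j\ge4\nu$. Since $\sum r_j\le R$, there is $0\le k<k_0$ with
\[
(k+1)r_{k+1}\le R/(4\nu).
\]
Keep the $k$ longest crossings and replace the others by paths on the tube boundaries. By \eqref{detour}, $y$ is then reached from $o$ by $k$ crossings of total length at most $R$, alternating with $k+1$ thick paths, each of length at most $s=2R\exp(R/(8\nu(k+1)))$. There are at most $k_0(R+1)^{k_0}$ choices for $k$ and the integer parts of the lengths of the $k$ crossings, taken in order. For each choice, (i) and (ii) show that the possible points $y$ are covered by
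\[
(Cs^\nu)^{k+1}C^ke^{(R+k)/2}\le CR^{\nu k_0}e^{5R/8}
\]
unit balls. The result follows.
\end{proof}

\section{Sheets and Path Lifting}\label{sec:sheets}

\subsection{Sheets}

Let $\rho$ be a quasi-Fuchsian representation of $\pi_1(S)$. A \emph{sheet} is a pair $(m,f)$, where $m$ is a smooth hyperbolic metric on $S$ and $f\colon(\til S,m)\to\CC$ is a $\rho$-equivariant map with Lipschitz constant less than $2$. Metrics carry the smooth topology and maps the uniform topology. If $f(q)$ is $\epsilon$-thick then $q$ is $\epsilon/2$-thick. The following is a form of the interpolation of Thurston and Canary \cite{Canary}.

\begin{lemma}\label{sweep}
The space of sheets is path connected, and every point of $\CC$ lies in the image of a sheet. If $\CC$ has interior, there is a path of sheets $(m_t,f_t)$ such that $F(q,t)=f_t(q)$ maps the boundary of $\til S\times[0,1]$ homeomorphically onto $\partial\CC$.
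\end{lemma}

\begin{proof}
Tholozan \cite[Corollary 3]{Tholozan} proved that the points of Teichm\"uller space which admit a $\rho$-equivariant map to $\HH^3$ with Lipschitz constant less than $2$ form a set homeomorphic to Teichm\"uller space. We may compose such maps with the nearest point retraction to $\CC$. So the metrics of any two sheets are joined by a path of metrics, each of which belongs to a sheet. A map which serves for one metric serves for all nearby ones, so finitely many maps suffice along the path. Two sheets with the same metric are joined through sheets by the geodesic homotopy, since the distance function of $\HH^3$ is convex. This proves connectivity.

The two pleated surfaces bounding $C_M$ give sheets, and a path between them gives $F$. This map is proper and has degree $\pm1$, so it is onto. If $\CC$ is a plane, it is itself the image of a sheet.
\end{proof}

\subsection{Lifting paths}

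The map $F$ need not be injective, so points with nearby images need not be close. The next lemma is our substitute for injectivity. It will be used twice, and we state it for general $\G$.

Let $\rho$ be convex cocompact, with $\operatorname{int}\CC\neq\emptyset$. Let $K$ be a compact $3$-manifold with fundamental group $\G$, and let $F\colon\til K\to\CC$ be a continuous equivariant map taking $\partial\til K$ homeomorphically onto $\partial\CC$. Let $\G$ act on a graph $\GG$. Suppose given an equivariant locally finite cover of $\til K$ by closed, possibly empty, sets $W_v$ indexed by the vertices of $\GG$. For $Y\subset\HH^3$ put
\[
V(Y)=\{v:F(W_v)\cap Y\ne\emptyset\}.
\]

\begin{lemma}\label{lift}
Assume that $d_\GG(v,w)\le1$ whenever $W_v$ meets $W_w$, and that $|V(B)|\le N$ for every unit ball $B$. For $i=0,1$ let $y_i\in\CC$ and $k_i\in\G\setminus\{1\}$ satisfy $l_i=d(y_i,\rho(k_i)y_i)\le L$. Then there are vertices $v_i\in V(\bar B(y_i,l_i+1))$ and integers $j_i\ne0$ with
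\[
d_\GG(v_i,k_i^{j_i}v_i)\le C,\qquad d_\GG(v_0,v_1)\le C(1+d(y_0,y_1)),
\]
where $C$ depends only on $N$ and $L$.
\end{lemma}

\begin{proof}
Choose $y_i'\in\operatorname{int}\CC$ within distance $1$ of $y_i$. Let $\beta\colon\mathbb R\to\operatorname{int}\CC$ be geodesic between consecutive integers, with $\beta(-n)=\rho(k_0)^ny_0'$ and $\beta(1+n)=\rho(k_1)^ny_1'$ for $n\ge0$. The sets $V_0=V(\beta[-1,0])$ and $V_1=V(\beta[1,2])$ have at most $N_1=N_1(N,L)$ elements, and $V_i\subset V(\bar B(y_i,l_i+1))$. The set $V_*=V(\beta[-1,2])$ has at most $C(1+d(y_0,y_1))$ elements.

Let $\mathcal A_i$ be the subgraph spanned by $\langle k_i\rangle V_i$. Call a component of $\mathcal A_i$, or any of its vertices, \emph{periodic} if the component is preserved by a non-trivial power of $k_i$. A non-periodic component meets each $\langle k_i\rangle$-orbit at most once, so has at most $N_1$ vertices. A periodic vertex $v$ satisfies $d_\GG(v,k_i^jv)\le2N_1$ for some $j\neq0$. This is clear if its component has at most $N_1$ vertices. Otherwise the ball of radius $N_1$ about $v$ in $\mathcal A_i$ contains two distinct vertices $u$ and $k_i^ju$, and the triangle inequality applies.

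Only finitely many vertices lie in non-periodic components of $\mathcal A_0$ which meet $V_0$, and they have trivial stabilisers in $\langle k_0\rangle$. So for large $n$ none of them belongs to $V(\beta(-n))=k_0^nV(\beta(0))$. Fix $n\ge2$ with this property and the corresponding one for $\mathcal A_1$ and $\beta(n+1)$.

The compact set
\[
\{(w,s)\in\til K\times[-n,n+1]:F(w)=\beta(s)\}
\]
contains a continuum meeting both $s=-n$ and $s=n+1$. Indeed $F$ is proper and has degree $\pm1$ over $\operatorname{int}\CC$. For smooth transverse approximations to $F$ and $\beta$, the set is a compact $1$-manifold with an odd number of boundary points at each end, so one of its arcs joins the two ends. A Hausdorff limit of such arcs is the required continuum.

Cover this continuum by the sets $W_v\times[j/2,(j+1)/2]$, $j\in\mathbb Z$. Connectivity gives a finite sequence $(u_t,s_t)$, with $s_t$ running from $-n$ to $n+1$, such that
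\[
u_t\in V(\beta(s_t)),\qquad|s_t-s_{t+1}|\le1,\qquad d_\GG(u_t,u_{t+1})\le1.
\]
At the first $t$ with $s_t\ge-1$, the vertex $u_t$ lies in $V_0$ and in the same component of $\mathcal A_0$ as the initial vertex. By the choice of $n$ it is periodic. Let $t_0$ be the last index with $s_t\in[-1,0]$ and $u_t$ periodic in $\mathcal A_0$. Let $t_1$ be the first later index with $s_t\in[1,2]$ and $u_t$ periodic in $\mathcal A_1$. It exists because the last index with $s_t\le2$ qualifies. Put $v_i=u_{t_i}$.

Between $t_0$ and $t_1$, each excursion of $s_t$ from $[-1,2]$ takes place, together with its two ends, in a non-periodic component of $\mathcal A_0$ or $\mathcal A_1$. So $v_0$ and $v_1$ are joined by a sequence in $V_*$ whose consecutive terms are at distance at most $N_1$. Deleting loops gives $d_\GG(v_0,v_1)\le N_1|V_*|$.
\end{proof}

\section{Surface Groups}\label{sec:surface}

In this section $\G=\pi_1(S)$. Our aim is the following estimate.

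\begin{theorem}\label{key}
Given $\epsilon,D>0$ there is $L=L(S,\epsilon,D)$ with the following property. Let $\rho\in\DD(\G)$, and let $I\subset S^1$ be an open arc whose endpoints $a,b$ have distinct images under $\ct=\ct_\rho$. Let $x$ be an $\epsilon$-thick point within distance $D$ of $[\ct(a),\ct(b)]$. Then there is $g\ne1$ with $g^\pm\in I$ and $d(x,\rho(g)x)\le L$.
\end{theorem}

It suffices to prove this when $\rho$ is quasi-Fuchsian and $\CC$ has interior. To see this, move $a,b$ slightly into $I$ so that they are fixed points, and take $\rho_n\to\rho$ as in Theorem~\ref{known}(a). For large $n$ the hypotheses hold for $\rho_n$ with constants $\epsilon/2$ and $D+1$. By strong convergence the resulting elements $g_n$ are constant along a subsequence, and this constant element serves for $\rho$.

So fix such a $\rho$. Moving $a,b$ slightly into $I$ again, we may now assume that they are \emph{not} fixed points. By (M1) we may also assume that $x\in[\ct(a),\ct(b)]$.

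\subsection{The ladder}

We first choose constants depending only on $S$. By (M2) there is $\epsilon_1\le1/2$ such that any point of $\HH^3$ moved at most $2L_0+4$ by two non-commuting elements is $2\epsilon_1$-thick. By Lemma~\ref{loops} there is $L_1\ge L_0$ such that each $\epsilon_1$-thick point of $(\til S,m)$ is moved at most $L_1$ by two primitive elements whose axes cross. Put $L_2=L_1+20$.

Let $\ell_m$ be the $m$-geodesic in $\til S$ from $a$ to $b$. For $\eta\in S^1\setminus\{a,b\}$, let $q_m(\eta)$ be the foot of the perpendicular from $\eta$ to $\ell_m$. It depends continuously on $m$. The \emph{ladder} and its map to $\HH^3$ are
\[
\LL=\{(m,f,q):(m,f)\text{ a sheet},\ q\in\ell_m\},\qquad\Phi(m,f,q)=f(q).
\]
A \emph{piece} is a path in $\LL$ of one of two kinds.
\begin{itemize}
\item \emph{Horizontal}: the sheet is fixed, and $q$ runs along a segment all of whose points are moved at most $L_2$ by one element $g\neq1$.
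\item \emph{Vertical}: a path $(m_t,f_t,q_{m_t}(\eta))$, $t\in[0,1]$, with $\eta$ fixed.
\end{itemize}
Subpaths of pieces are pieces. The image of a piece can be arbitrarily long. We shall show that it nevertheless looks small from $x$ if it is far away, and that few pieces are needed to join two points of $\LL$.

\subsection{The visual size of a piece}

\begin{prop}\label{small}
If the image of a piece under $\Phi$ misses the open ball $B(x,R)$, then its visual diameter from $x$ is at most $Ce^{-R/8}$.
\end{prop}

\begin{proof}
For horizontal pieces this follows from Lemma~\ref{tube}. Consider a vertical piece, and write $q_t=q_{m_t}(\eta)$ and $y_t=f_t(q_t)$. Seen from $q_t$, the points $a,b,\eta$ make pairwise angles of at least $\pi/2$.

A point $y\in\CC$ moved at most $L$ by two non-commuting elements lies within distance $L$ of a $\mu$-thick point of $\CC$. For if $y$ is in a thin tube, one of the two elements moves it out of that tube. By Lemmas~\ref{sweep} and~\ref{loops} this applies to $x$.

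Let $\bar x\in M$ be the image of $x$. Let $\mathcal N$ be a maximal $3$-separated set of $\mu$-thick points of $C_M$, and let $\mathcal T$ be the set of $\mu$-thin tubes of $M$. Both sets are finite. By Proposition~\ref{growth}, at most $Ce^{3r/4}$ points of $\mathcal N$ lie within distance $r$ of $\bar x$. The same bound holds for $\mathcal T$ by (M3), since the shortest path from $\bar x$ to a tube not containing it ends at a thick point of $C_M$. Hence
\begin{equation}\label{sum}
\sum_{Z\in\mathcal N\cup\mathcal T}\exp\bigl(-\max\{R/2,\,d_M(\bar x,Z)\}\bigr)\le Ce^{-R/8}.
\end{equation}
We will cover the path $y_t$ using boundedly many lifts of each $Z$.

Choose $\epsilon_0<\mu/2$ so small that primitive closed geodesics shorter than $\epsilon_0$ on a hyperbolic surface are simple. Require also that a hyperbolic isometry of $\HH^2$ which moves a point $q$ less than $\epsilon_0$ moves every point of $S^1$ through an angle less than $\pi/2$, as seen from $q$.

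\smallskip
\emph{Times at which $q_t$ is $\epsilon_0$-thick.} By Lemma~\ref{loops} there are three arcs containing $a,b,\eta$ respectively, each of visual length at most $\pi/8$ from $q_t$, whose endpoints are the attracting fixed points of six elements moving $q_t$ at most $C$. Let $A_t\subset(S^1)^3$ be the product of these arcs. For any triple in $A_t$, the $m_t$-foot of its third point on the geodesic joining the first two is within a bounded distance of $q_t$. For the triple $g(a,b,\eta)$ this foot is $gq_t$. As $q_t$ is thick,
\begin{equation}\label{box}
\#\{g\in\G:g(a,b,\eta)\in A_t\}\le C.
\end{equation}

Fix a lift $\til Z\in\HH^3$ of each $Z\in\mathcal N$. Two of the six elements do not commute, so $d(y_t,\rho(\gamma)\til Z)\le C$ for some $Z\in\mathcal N$ and $\gamma\in\G$. We claim that for each $Z$ only boundedly many $\gamma$ occur. The conjugates of the six elements by $\gamma^{-1}$ move $\til Z$ a bounded distance under $\rho$. So by (M1) there are boundedly many possibilities for $\gamma^{-1}A_t$. If $\gamma^{-1}A_t=\gamma'^{-1}A_{t'}$, then $\gamma\gamma'^{-1}(a,b,\eta)\in A_t$. By \eqref{box}, each possibility therefore accounts for boundedly many $\gamma'$, which proves the claim.

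Each ball $B(\rho(\gamma)\til Z,C)$ which occurs is at distance at least $\max\{R,d_M(\bar x,Z)\}-C$ from $x$. Its visual diameter is thus at most a constant times the corresponding term of \eqref{sum}.

\smallskip
\emph{Times at which $q_t$ is not $\epsilon_0$-thick.} Now a primitive element $g$, representing a simple curve, moves $q_t$ less than $\epsilon_0$. So $y_t$ lies in the $\mu$-thin tube $T_g\subset\HH^3$ of $\rho(g)$, and $d(y_t,\rho(g)y_t)<\mu$. The isometries $g^s$, $|s|\le1$, in the one-parameter group through $g$ also move $q_t$ less than $\epsilon_0$. By the choice of $\epsilon_0$,
\begin{equation}\label{slow}
\text{no arc $[u,gu]\subset S^1\setminus\{g^\pm\}$ contains two of $a,b,\eta$.}
\end{equation}

This condition does not involve the metric. We claim that it holds for only boundedly many elements of the conjugacy class of $g$. Choose any hyperbolic metric $m'$ in which this class has length $1$, and let $q'=q_{m'}(\eta)$. Suppose that the axis of a conjugate $g'$ is at a large distance $s$ from $q'$, with nearest point $q''$. Seen from $q'$, two of $a,b,\eta$ make an angle at least $\pi/4$ with $q''$. Seen from $q''$, these two make an angle at most $Ce^{-s}$ with $q'$. They therefore lie on the same side of the axis, and their feet on it are less than $1$ apart. So $g'$ violates \eqref{slow}. Thus the conjugates satisfying \eqref{slow} have axes within a bounded distance of $q'$. Distinct axes are uniformly separated by the collar lemma, and the claim follows.

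So only boundedly many lifts $T_g$ of each $Z\in\mathcal T$ occur. If $d(x,T_g)\ge R/2$, we use $T_g$ itself as a covering set; its visual diameter is at most $Ce^{-d(x,T_g)}$. Otherwise $d_M(\bar x,Z)<R/2$, and we use the two sets of visual diameter at most $Ce^{-R/2}$ given by Lemma~\ref{tube}. In both cases the visual diameters are at most a constant times the corresponding term of \eqref{sum}.

\smallskip
The path $y_t$ is connected, so \eqref{sum} completes the proof.
\end{proof}

\subsection{Joining points of the ladder}

Define a graph $\GG$ as follows. Its vertices are the primitive $g\in\G$ with translation length at most $L_1$ in the metric of some sheet. For a metric $m$ put
\[
U_m(g)=\operatorname{Axis}_m(g)\cup\{q:d_m(q,gq)\le L_1\}.
\]
This convex set is either the axis or a closed metric neighbourhood of it. Join $g$ to $g'$ if $U_m(g)$ meets $U_m(g')$ for the metric $m$ of some sheet. In particular, vertices whose axes cross or coincide are adjacent. The group $\G$ acts on $\GG$ by conjugation.

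\begin{lemma}\label{anchor}
To each $\lambda=(m,f,q)\in\LL$ one can assign a vertex $k(\lambda)$ with $q\in U_m(k(\lambda))$, in such a way that
\[
d_\GG(k(\lambda_0),k(\lambda_1))\le C\bigl(1+d(\Phi(\lambda_0),\Phi(\lambda_1))\bigr).
\]
\end{lemma}

\begin{proof}
If $q$ is not $\epsilon_1$-thick, let $k$ be a primitive element moving it less than $\epsilon_1$. Otherwise let $k,h$ be primitive elements with crossing axes which move $q$ at most $L_1$. Set $k(\lambda)=k$.

Take $F$ from Lemma~\ref{sweep} and put $W_g=\{(q,t):d_{m_t}(q,gq)\le L_0\}$. These sets cover $\til S\times[0,1]$, and $\rho(g)$ moves each point of $F(W_g)$ at most $2L_0$. By (M2) the hypotheses of Lemma~\ref{lift} hold with $N=N(S)$. Apply that lemma with $y_i=\Phi(\lambda_i)$ and $k_i=k(\lambda_i)$. It remains to bound $d_\GG(v_i,k_i)$. We drop the index $i$. If $v$ commutes with $k$ they have the same axis, so assume that it does not.

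If $q$ were not $\epsilon_1$-thick, $\rho(k)$ would move $y$ less than $2\epsilon_1\le1$. Then $v\in V(\bar B(y,2))$, so $\rho(v)$ would move $y$ at most $2L_0+4$. This contradicts the choice of $\epsilon_1$. Hence $q$ is $\epsilon_1$-thick and $h$ is defined.

Take a path $\pi$ of bounded length in $\GG$ from $v$ to $k^jvk^{-j}$, where $j\ne0$. Its translates under the powers of $k^j$ form a bi-infinite path. The fixed points of $k^{nj}vk^{-nj}$ tend to the two fixed points of $k$ as $n\to\pm\infty$. So this path has vertices whose axes lie on each side of the axis of $h$. Either the axis of one of its vertices meets that of $h$, or there are consecutive vertices $u,u'$ with axes on opposite sides. In the second case choose the metric $m$ of a sheet for which $U_m(u)\cup U_m(u')$ is connected; the axis of $h$ meets this union. In both cases $h$ is within distance $1$ of a translate of $\pi$. Thus some $k^nhk^{-n}$ is within a bounded distance of $v$. Its axis crosses that of $k$, so $d_\GG(v,k)\le C$.
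\end{proof}

\begin{cor}\label{join}
For $R\ge1$, any two points of $\LL$ with images in $\bar B(x,R)$ are joined in $\LL$ by a concatenation of at most $CR$ pieces.
\end{cor}

\begin{proof}
For a vertex $g$, let $J_m(g)$ be the closure of the nearest point projection of $U_m(g)$ to $\ell_m$. It is a compact segment containing $q_m(g^\pm)$. Put $\LL_g=\{(m,f,q):q\in J_m(g)\}$. Each $\lambda$ lies in $\LL_{k(\lambda)}$, and $\LL_g$ meets $\LL_{g'}$ when $g,g'$ are adjacent. By Lemma~\ref{anchor} it suffices to join any two points of $\LL_g$ by at most six pieces.

Suppose that $g$ has translation length at most $L_1$ in $m$. Then $J_m(g)$ gives a single horizontal piece. Indeed, if its length is at most $10$, an element which moves one of its points at most $L_0$ moves all of them at most $L_2$. If it is longer, thinness of quadrilaterals places it within distance $10$ of $U_m(g)$, and then $g$ moves its points at most $L_2$.

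Fix a sheet $(m',f')$ in which $g$ has translation length at most $L_1$. We join each $(m,f,q)\in\LL_g$ to $(m',f',q_{m'}(g^+))$ by at most three pieces. If $g$ has translation length at most $L_1$ in $m$, move horizontally to $q_m(g^+)$ and then vertically, using Lemma~\ref{sweep}. Otherwise $U_m(g)$ is the axis, so $q$ lies between $q_m(g^-)$ and $q_m(g^+)$. Write $q=q_m(\eta)$ and follow the vertical piece of $\eta$ along a path of sheets towards $(m',f')$. If it meets the vertical piece of $g^+$ or $g^-$, switch to that piece. Either way we arrive in $J_{m'}(g)$, and one horizontal piece finishes the path.
\end{proof}

\subsection{Proof of Theorem~\ref{key}: conclusion}

We claim that $R_0=d(x,\Phi(\LL))$ is bounded. Assume $R_0>2$. Let $\Theta(R)$ be the visual diameter from $x$ of $\Phi(\LL)\cap\bar B(x,R)$, taken to be $0$ if this set is empty.

Let $R\ge1$. Join two points of $\LL$ with images in $\bar B(x,R+1)$ by Corollary~\ref{join}. Apply Proposition~\ref{small} to the parts of the image path before its first and after its last visit to $\bar B(x,R)$, or to the whole path if there is no visit. This gives
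\[
\Theta(R+1)\le\Theta(R)+C(R+1)e^{-R/8}.
\]
For any sheet, $f$ is an equivariant quasi-isometric embedding, so $f(\ell_m)$ runs from $\ct(a)$ to $\ct(b)$. These points are antipodal as seen from $x$. Hence $\Theta(R)\to\pi$ as $R\to\infty$, and
\[
\pi\le C\sum_{R\in\mathbb N,\ R\ge R_0-1}(R+1)e^{-R/8}.
\]
This bounds $R_0$.

So there is $(m,f,q)\in\LL$ with $d(x,f(q))\le C$. By (M1), $f(q)$ and hence $q$ are uniformly thick. Since $q\in\ell_m$, the arc $I$ has visual length $\pi$ from $q$. Lemma~\ref{loops} gives $g$ with $g^\pm\in I$ and $d_m(q,gq)\le C$. Then $d(x,\rho(g)x)\le C$, as required.\qed

\subsection{Proof of Theorem~\ref{thmB}}

We may assume that $\epsilon$ is less than the Margulis constant. Let $\tau(y)$ be the distance from $y\in\HH^3$ to the set of $\epsilon$-thick points. Let $I_j$ be the open arc from $\xi_{j-1}$ to $\xi_j$, and discard the indices for which $\ct(\xi_{j-1})=\ct(\xi_j)$. Let $x_j$ be the point of $[\ct(\xi_{j-1}),\ct(\xi_j)]$ nearest to $O$, so that $|\ct(\xi_j)-\ct(\xi_{j-1})|\le Ce^{-d(O,x_j)}$. We claim that for all $y\in\HH^3$,
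\begin{equation}\label{count}
\#\{j:d(x_j,y)\le1\}\le Ce^{2\tau(y)}.
\end{equation}

If $x_j$ is thick, put $x_j'=x_j$. Otherwise $x_j$ lies in a thin component $T$, which has one or two ideal points. The connected set $\ct(\bar I_j)$ has visual diameter $\pi$ from $x_j$. So it contains a point $z$ making an angle at least $\pi/5$ with each ideal point of $T$. Let $x_j'$ be the point where $[x_j,z]$ leaves $T$. Along a ray making angle $\varphi$ with an ideal point, the Busemann function of that point increases in time $t$ by $\log(\cosh t-\cos\varphi\sinh t)$. For $\varphi\ge\pi/5$ this is at least $t-C$. For a tube, the mean of the two Busemann functions is $\log\cosh$ of the distance to the axis, up to a constant. For both horoballs and tubes we conclude that
\[
d(x_j,x_j')\le\tau(x_j)+C.
\]

The point $x_j'$ is thick and lies in the convex hull of at most three points of $\ct(\bar I_j)$. It is therefore within distance $1$ of a geodesic joining two of them. Theorem~\ref{key} gives $g_j$ with $g_j^\pm\in I_j$ and $d(x_j',\rho(g_j)x_j')\le L$. The $g_j$ are distinct, so by (M1) a unit ball contains $x'_j$ for only boundedly many $j$. If $d(x_j,y)\le1$ then $x_j'\in B(y,\tau(y)+C)$, and this ball is covered by $Ce^{2\tau(y)}$ unit balls. This proves \eqref{count}.

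It follows that the sum in Theorem~\ref{thmB} is at most
\[
C\int_{\HH^3}e^{2\tau(y)}e^{-p\,d(O,y)}\,dy.
\]
Since $p>2$, the integral over the thick points is bounded. If $Q$ is closed and convex and $y_0$ is its nearest point to $O$, then $d(O,y)\ge d(O,Q)+d(y_0,y)-C$ on $Q$. Hence $\int_Qe^{-p\,d(O,y)}dy\le Ce^{-p\,d(O,Q)}$. For a thin component $T$, the set $\{y\in\bar T:\tau(y)\ge s\}$ is convex. As $O$ is thick, its distance from $O$ is at least $d(O,T)+s$. So the integral over $T$ is at most
\[
C\sum_{s=0}^\infty e^{2s}e^{-p(d(O,T)+s)}\le Ce^{-p\,d(O,T)}.
\]
By (M3), the points of the different $\bar T$ nearest to $O$ are uniformly separated. Since $p>2$, the sum over $T$ is bounded. This proves the first assertion.

Parametrise $S^1$ by $[0,1]$. Let $w_p(t)$ be the supremum of the sums in the theorem over partitions of $[0,t]$. This function is continuous \cite[Chapter 5]{FV} and bounded by $C_p=C(S,\epsilon,p)$, and $|\ct(t)-\ct(s)|^p\le w_p(t)-w_p(s)$ for $s<t$. With $p_k=2+1/k$, put
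\[
\psi(t)=t+\sum_{k\ge1}2^{-k}w_{p_k}(t)/C_{p_k}.
\]
Then $\psi$ is continuous and strictly increasing, $1\le\psi(1)\le2$, and $|\ct(t)-\ct(s)|^{p_k}\le2^kC_{p_k}|\psi(t)-\psi(s)|$ for every $k$. Take $\theta$ to be the inverse of $\psi/\psi(1)$.\qed

\begin{proof}[Proof of Corollary~\ref{corC}]
Since $H$ is discrete, $O$ is uniformly thick for the groups $\rho_n(\G)$. By Theorem~\ref{thmB} and the Arzel\`a--Ascoli theorem, a subsequence of $\ct_n\circ\theta_n$ converges uniformly. The image $Z$ of the limit map is the Hausdorff limit of the limit sets. It contains the loxodromic fixed points of $H$, and hence contains $\Lambda_H$.

Suppose that $z\in Z\setminus\Lambda_H$, and take $w\in\Lambda_H$. Let $L\ge1$ be given by Theorem~\ref{key} for $\epsilon=D=1$. A point $x\in[w,z]$ close enough to $z$ is $(L+2)$-thick for $H$. For large $n$ it is then $(L+1)$-thick for $\rho_n(\G)$, and within distance $1$ of a geodesic joining two limit points of that group. This contradicts Theorem~\ref{key}. So $\Lambda_H=Z$ is a continuous image of the circle, and is therefore locally connected.
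\end{proof}

\section{Algebraic Limits}\label{sec:limits}

\subsection{Manifolds with incompressible boundary}

We return to a general $\G$ and extend Theorem~\ref{key}. As in \cite{Klarreich,DM}, we pass to the boundary subgroups by coning them off, in the manner of Farb \cite{Farb}. The uniformity in $\rho$ comes from Lemma~\ref{lift}.

\begin{prop}\label{general}
Given $B,\epsilon,D>0$, there are $L$ and a non-decreasing function $\omega$, with $\omega(t)\to0$ as $t\to0$, such that the following holds. Let $\rho\in\DD_B$, let $a,b\in\Lambda_\G$ have distinct images under $\ct=\ct_\rho$, and let $x$ be an $\epsilon$-thick point within distance $D$ of $[\ct(a),\ct(b)]$. Then there is $g\ne1$ with
\[
d(x,\rho(g)x)\le L,\qquad|g^\pm-a|\le\omega(|a-b|).
\]
\end{prop}

It will be important that $L$ does not depend on $d(O,x)$.

\begin{proof}
As for Theorem~\ref{key}, Theorem~\ref{known}(a) reduces us to convex cocompact $\rho$ with $\operatorname{int}\CC\ne\emptyset$. Replacing $\G$ by another convex cocompact realisation changes $\Lambda_\G$ by an equivariant homeomorphism, which affects only $\omega$. By Theorem~\ref{known}(b) we may thus assume that the convex hull $X$ of $\Lambda_\G$ contains $O$, and that there is an equivariant homeomorphism $\psi\colon X\to\CC$. We have no metric control of $\psi$.

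Call the components $P$ of $\partial X$ \emph{planes}. Since $\G$ is not a free product, the stabiliser $\G_P$ is a closed surface group, and both $\G_P$ and $\rho(\G_P)$ are quasi-Fuchsian. Let $\Lambda_P$ be the limit set of $\G_P$, and let $\CC_P$ be the convex hull of $\ct(\Lambda_P)$. There are finitely many orbits of planes. Each plane is at bounded Hausdorff distance from the hull of its $\Lambda_P$, so the planes are uniformly quasi-convex. Also $\psi(P)\subset\CC_P$, because each face or bending line in $\psi(P)$ has its ideal points in $\ct(\Lambda_P)$.

\smallskip
\emph{Step 1: a controlled map.} For one plane $P$ in each orbit, choose the attracting fixed points of three pairwise non-commuting elements of $\G_P$. Their images under $\ct_\rho$ are distinct and continuous in $\rho\in\DD(\G)$, hence uniformly separated on $\DD_B$. In particular $d(O,\CC)\le C$.

Fix a triangulation of $X/\G$. Map the lifted vertices equivariantly into $\rho(\G)O$, extend by straight simplices and retract to $\CC$. This gives a continuous equivariant map $\phi\colon X\to\CC$ with $d(\phi(u),\rho(\gamma)O)\le C(r)$ whenever $d(u,\gamma O)\le r$. Translating the chosen triples, we obtain:
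\begin{itemize}
\item[($*$)] If $u\in X$ and $d(u,P)\le r$, there are three points of $\Lambda_P$ such that any two of them, $\zeta$ and $\zeta'$, satisfy $d(u,[\zeta,\zeta'])\le C(r)$ and $d(\phi(u),[\ct(\zeta),\ct(\zeta')])\le C(r)$.
\end{itemize}
In particular $d(\phi(u),\CC_P)\le C(r)$.

\smallskip
\emph{Step 2: the graph of planes.} Choose $r_0$ so that the closed $r_0$-neighbourhoods $N(P)\subset X$ of the planes cover $X$. Let $\GG$ have the planes as vertices, with $P,P'$ adjacent if $N(P)$ meets $N(P')$. Planes at a bounded distance in $X$ are at a bounded distance in $\GG$. We claim that
\begin{equation}\label{planes}
d_\GG(P_0,P_1)\le C\bigl(1+d(\CC_{P_0},\CC_{P_1})\bigr).
\end{equation}

Attach a collar to form $\til K=X\cup(\partial X\times[0,1])$. Let $F$ be $\phi$ on $X$, and the geodesic homotopy from $\phi$ to $\psi$ on the collar. Put $W_P=N(P)\cup(P\times[0,1])$. By convexity, $F(W_P)$ lies within a bounded distance of $\CC_P$.

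By Lemma~\ref{sweep}, each point of $\CC_P$ is moved a bounded distance by $\rho(k)$ for some $k\in\G_P\setminus\{1\}$. So if $F(W_P)$ meets a given unit ball, then by (M2), $\G_P$ meets one of boundedly many maximal cyclic subgroups non-trivially. The axis in $X$ of that subgroup then lies in a bounded neighbourhood of $P$. For a given axis this happens for only boundedly many $P$. Thus the hypotheses of Lemma~\ref{lift} hold.

Apply the lemma to points $y_i\in\CC_{P_i}$, with $k_i\in\G_{P_i}$ as just described. We obtain planes $Q_i$ with $d_\GG(Q_0,Q_1)\le C(1+d(y_0,y_1))$, and paths of bounded length in $\GG$ from $Q_i$ to $k_i^{j_i}Q_i$. Take $u\in Q_i$. By quasi-convexity and thinness of polygons, $[u,k_i^{j_i}u]$ lies within a bounded distance of the union of the planes on this path. Translation lengths in $\G$ are bounded below, so this segment also passes within a bounded distance of the axis of $k_i$, and hence of $P_i$. Therefore $d_\GG(P_i,Q_i)\le C$, and \eqref{planes} follows.

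\smallskip
\emph{Step 3: finding a plane near $x$.} Let $\ell=[a,b]\subset X$, and let $J(P)$ be the nearest point projection of $N(P)$ to $\ell$. By quasi-convexity, the interval $J(P)$ either has bounded length or lies within a bounded distance of $P$. So there is $r_1\ge r_0+1$, depending only on $\G$, such that each $J(P)$ lies in the $r_1$-neighbourhood of a single plane. Call an interval of $\ell$ with this property \emph{peripheral}. Unit intervals are peripheral.

Cut a long segment of $\ell$ into the least possible number of peripheral segments $[u_{i-1},u_i]$, with associated planes $P_i$. The interval $J(P_i)$ comes within $r_1$ of $u_i$, and the intervals of adjacent planes intersect. So $[u_i,u_j]$ is covered by $d_\GG(P_i,P_j)+C$ peripheral intervals. Minimality gives $|i-j|\le d_\GG(P_i,P_j)+C$.

The segment $\sigma_i=[\phi(u_{i-1}),\phi(u_i)]$ lies within a bounded distance of $\CC_{P_i}$. By \eqref{planes}, at most $CR$ of these segments meet $B(x,R)$, for each $R\ge1$. If $R_0=\min_id(x,\sigma_i)$, their union therefore has visual diameter at most $C(R_0+1)e^{-R_0}$ from $x$. As the long segment exhausts $\ell$, the ends of this union tend to $\ct(a)$ and $\ct(b)$. The angle these subtend at $x$ is bounded below in terms of $D$. Hence $R_0\le C$ for a sufficiently long segment.

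\smallskip
\emph{Step 4: conclusion.} We have found a plane $P$ and points $u,u'\in\ell$ within distance $r_1$ of $P$ such that $d(x,[\phi(u),\phi(u')])\le C$. The three points given by ($*$) for $u$ make definite angles with one another at $u$. So two of them make a definite angle with the direction of $O$. These two are within Euclidean distance $Ce^{-d(O,u)}$ of $u$. Since $u\in[a,b]$, they are within $C|a-b|$ of $a$. Choose two points for $u'$ in the same way.

By ($*$), $x$ is within a bounded distance of the convex hull of the images of these four points. It is thus within a bounded distance of $[\ct(\zeta),\ct(\zeta')]$ for two of them, $\zeta\neq\zeta'$. The curves $\Lambda_P$ are uniform quasicircles, so one of the two arcs of $\Lambda_P$ between $\zeta$ and $\zeta'$ has diameter at most $C|\zeta-\zeta'|$. Apply Theorem~\ref{key} to this arc and $\rho|_{\G_P}$. We obtain $g$ with $d(x,\rho(g)x)\le C$ and $|g^\pm-a|\le C|a-b|$.
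\end{proof}

\subsection{Proof of Theorem~\ref{thmA}}

Choose $B$ so that all $\rho_n$ lie in $\DD_B$, and put $G_\infty=\rho_\infty(\G)$. Recall that $O$ is uniformly thick and that $\ct_n\to\ct_\infty$ at every fixed point.

\subsubsection{Proof of (1)}
Choose $D$ so that $d(O,[z,w])\le D$ whenever $|z-w|\ge\delta/3$, and take $L,\omega$ from Proposition~\ref{general} for $x=O$. By (M1), the sets
\[
F_n=\{g^+:g\ne1,\ d(O,\rho_n(g)O)\le L\}
\]
have at most $N$ elements, with $N$ independent of $n$. Let $t>0$ be so small that $\ct_\infty$ varies by less than $\delta/3$ over distances at most $t$. Take a finite $t$-dense set $A\subset\Lambda_\G$ of fixed points. For large $n$ we have $|\ct_n-\ct_\infty|<\delta/3$ on $A$. If then $|\ct_n(a)-\ct_\infty(a)|>\delta$, choose $b\in A$ with $|a-b|\le t$. We get $|\ct_n(a)-\ct_n(b)|>\delta/3$, so $a$ is within $\omega(t)$ of $F_n$. Since $t$ can be arbitrarily small, this proves (1).

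\subsubsection{Proof of (2)}
Given a subsequence, call $(\xi,z)$ a \emph{defect} for it if $z\ne\ct_\infty(\xi)$ and there are $\xi_n\to\xi$ with $\ct_n(\xi_n)\to z$ along the whole subsequence. Its \emph{size} is $|z-\ct_\infty(\xi)|$. The convergence fails to be uniform at $\xi$ exactly when some subsequence has a defect $(\xi,z)$.

\begin{lemma}\label{defect}
For each $\epsilon>0$ there is $L$ with the following property. Let $(\xi,z)$ be a defect for a subsequence. Let $x$ be within distance $1$ of $[z,\ct_\infty(\xi)]$, and $\epsilon$-thick for $\rho_n(\G)$ for all large $n$ in the subsequence. Then along the subsequence there are $g_n\in\G$ with $g_nO\to\xi$ and $d(x,\rho_n(g_n)x)\le L$.
\end{lemma}

\begin{proof}
By a diagonal argument there are fixed points $\eta_n\to\xi$ with $\ct_n(\eta_n)\to\ct_\infty(\xi)$. Apply Proposition~\ref{general} to $\xi_n,\eta_n$ with $D=2$. This gives $g_n\ne1$ with $d(x,\rho_n(g_n)x)\le L$ and $g_n^\pm\to\xi$. The segment $[O,g_nO]$ passes within a bounded distance of the axis of $g_n$, so $g_nO\to\xi$.
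\end{proof}

By (M1) any given point $x$ is uniformly thick along the sequence. So if $(\xi,z)$ is a defect, the lemma shows that $\xi\in E$.

Conversely let $\xi\in E$, with corresponding elements $g_n$. Pass to a subsequence so that $\rho_n(g_n)\to h$ and $g_n^{-1}O\to\xi'$. Choose a fixed point $\eta\ne\xi'$ with $h\ct_\infty(\eta)\ne\ct_\infty(\xi)$. Then $g_n\eta\to\xi$, while $\ct_n(g_n\eta)=\rho_n(g_n)\ct_n(\eta)\to h\ct_\infty(\eta)$. This is a defect, and (2) is proved.

\subsubsection{Proof of (3) and (4)}
Let $\xi\in E$, and pass to a subsequence with a defect $(\xi,z)$. Defects are permuted by $\G$ and persist in further subsequences. By (1),
\begin{itemize}
\item[($**$)] for a given subsequence and $\delta>0$, only finitely many points of $\Lambda_\G$ carry a defect of size greater than $\delta$.
\end{itemize}
Suppose that $z_0=\ct_\infty(\xi)$ is not a parabolic fixed point of $G_\infty$. There are two cases.

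\smallskip
\emph{Case 1: $z_0$ is a conical limit point of $G_\infty$.} There are distinct $\gamma_j\in\G$ with $\rho_\infty(\gamma_j)^{-1}O$ at a bounded distance from $[z,z_0]$. The sizes of the defects $(\gamma_j\xi,\rho_\infty(\gamma_j)z)$ are then bounded below. By ($**$) two of the points $\gamma_j\xi$ coincide, so $\xi=k^+$ for some $k\neq1$. By assumption $\rho_\infty(k)$ is loxodromic. Its attracting fixed point is $z_0$; let $z_1$ be the other.

Take $\xi_n\to\xi$ with $\ct_n(\xi_n)\to z$. Since $\ct_n(k^+)\to z_0$, we have $\xi_n\neq k^+$ for large $n$. After passing to a subsequence there are therefore $j_n\to+\infty$ with $k^{-j_n}\xi_n\to\xi'\notin\{k^+,k^-\}$. As $z\ne z_0$ and $\rho_n(k)\to\rho_\infty(k)$, for each $j$ we have
\[
\ct_n(k^{j-j_n}\xi_n)=\rho_n(k)^{j-j_n}\,\ct_n(\xi_n)\longrightarrow z_1\qquad(n\to\infty).
\]
On the other hand $\ct_\infty(k^j\xi')\to z_0$ as $j\to+\infty$. So for all large $j$ the pair $(k^j\xi',z_1)$ is a defect of size greater than $|z_0-z_1|/2$. The points $k^j\xi'$ are distinct, which contradicts ($**$).

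\smallskip
\emph{Case 2: $z_0$ is not conical.} Pass to a subsequence so that $\rho_n(\G)$ converges geometrically to $H$. Fix $\epsilon$ less than the Margulis constant, and let $L\ge\epsilon$ be given by Lemma~\ref{defect} for $\epsilon/2$.

Take a ray to $z_0$ in the convex hull of the limit set of $G_\infty$. Its projection to $M_\infty$ is proper. No tail of the ray lies in one thin component, because $z_0$ is not fixed by any non-trivial element of $G_\infty$. So the ray contains $\epsilon$-thick points $x_j\to z_0$ whose projections exit a geometrically infinite end. By (M1), the balls of radius $L+1$ about these projections miss a fixed smaller neighbourhood of the cusps. By Theorem~\ref{known}(c), they embed in $\HH^3/H$ for large $j$.

Fix such an $x=x_j$ within distance $1$ of $[z,z_0]$. Every element of $H$ which moves $x$ at most $L$ belongs to $G_\infty$. In particular $x$ is $\epsilon$-thick for $H$, and so $\epsilon/2$-thick for $\rho_n(\G)$ when $n$ is large. Lemma~\ref{defect} gives $g_n$ with $g_nO\to\xi$ and $d(x,\rho_n(g_n)x)\le L$. A subsequence of $\rho_n(g_n)$ converges to an element of $H$, which must lie in $G_\infty$. By \eqref{const}, $g_n$ is eventually constant along this subsequence. This contradicts $g_nO\to\xi$.

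\smallskip
Thus $\ct_\infty(E)$ consists of parabolic fixed points. There are countably many of these, so $E$ is countable by Theorem~\ref{ct}. This proves (3).

If $G_\infty$ is geometrically finite, Theorem~\ref{ct} shows further that $E$ consists of fixed points of elements of $\G$. The maps $\ct_n$ converge to $\ct_\infty$ at such points, and they do so at all other points by (2). This proves (4) and completes the proof of Theorem~\ref{thmA}.\qed

\end{document}
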